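\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}

\begin{document}
\title{Taut foliations and left orders on three-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small\underline{Abstract} -- We prove that every closed orientable $3$-manifold with a co-oriented taut foliation has left-orderable fundamental group, whatever its torus decomposition. This is one of the implications of the L-space conjecture. In a rational homology sphere the order can be chosen so that all positively transverse loops through a given point are positive. We first approximate the foliation by foliations whose leaves are planes and annuli with hyperbolic holonomy. We then show that, in any dimension, the branched leaf space of a foliation with hyperbolic holonomy maps equivariantly onto the real line. As a consequence, pseudo-Anosov flows with co-orientable stable foliation exist only in manifolds with left-orderable fundamental group.}

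\tableofcontents

\section{Introduction}

The aim of this article is to turn the action of a $3$-manifold group on the leaf space of a taut foliation into an action on the real line.

Taut foliations and pseudo-Anosov flows are studied largely through the leaf spaces of their lifts to the universal cover. These spaces are one dimensional and simply connected, but they usually branch. Much more can be said when the group preserves a line. This is the starting point of the work of Barbot and Fenley \cite{BF} on free Seifert pieces. The fiber of such a piece has an axis in the leaf space, the group of the piece acts on that axis, and the flow in the piece is recovered from the resulting actions. In general there is no such axis for the whole fundamental group.

Whether an action on the line exists anyway is a well known problem. The \emph{L-space conjecture} \cite{BGW,Ju} predicts that three properties of a closed, orientable, irreducible $3$-manifold are equivalent: it has a co-oriented taut foliation, its fundamental group is left-orderable, and it is not a Heegaard Floer L-space. The first implies the third \cite{OS,Bo,KR}. We prove that the first implies the second.

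\begin{main}
Let $M$ be a closed, connected, orientable $3$-manifold with a co-oriented taut foliation $\F$. Then $\pi_1(M)$ is left-orderable.

Moreover, if $b_1(M)=0$, then for every $x\in M$ there is a left order on $\pi_1(M,x)$ in which every loop at $x$ that is positively transverse to $\F$ is positive.
\end{main}

The second statement bears on Thurston's question about left orders compatible with a taut foliation; see \cite[\S8.1]{Ca3} and the introduction of \cite{Zu}. The theorem also bears on a problem singled out in \cite{BF}, that of deciding which manifolds carry pseudo-Anosov flows; see section \ref{applications}.

A germ of homeomorphism of the line at a fixed point is a \emph{contraction} if it is topologically conjugate to $t\mapsto t/2$ or to $t\mapsto -t/2$. A codimension one foliation has \emph{hyperbolic holonomy} if only countably many leaves have non-trivial holonomy, and the holonomy group of each of these is generated by a contraction. The Main theorem is a consequence of two independent results.

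\begin{thmA}
Let $\F$ be a co-oriented taut foliation of a closed orientable $3$-manifold with $b_1=0$. After an isotopy, $\F$ is a limit of co-oriented foliations that have hyperbolic holonomy and all of whose leaves are planes or annuli.
\end{thmA}

The convergence is uniform convergence of the holonomy across the faces of a fixed triangulation, as explained in section \ref{background}.

\begin{thmB}
Let $\F$ be a co-oriented codimension one $C^0$ foliation with hyperbolic holonomy in a connected manifold $M$ of any dimension. There are a homomorphism $\rho:\pi_1(M)\to\mathrm{Homeo}_+(\R)$ and a continuous $\rho$-equivariant map $\mathrm{dev}:\widetilde M\to\R$ that is constant on leaves and strictly increasing along positive transversals.
\end{thmB}

\head{Sketch of the proof of the Main theorem}

To map a branched leaf space to a line, one has to identify the transversals lying just above two non-separated leaves. Their lower halves are already identified, so the task is to continue a holonomy map past the end of its domain. The difficulty is equivariance. A set of non-separated leaves may be permuted with finite order by an element of the group. In a toroidal manifold it may be preserved by a $\mathbb Z^2$, or by the group of an entire piece. The continuations must then satisfy all the relations of that subgroup.

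We never examine these subgroups. We add to the holonomy pseudogroup a \emph{reflection} at each of the two leaves, commuting with its holonomy, and continue the map by symmetry. Every relation that holds below then holds above. Hyperbolicity is what makes such reflections exist. We choose them at random, so that the new periodic points they create are hyperbolic too. A transfinite repetition yields a pseudogroup in which maps can always be continued, and in only one way. The foliation then has a developing map. This proves Theorem B.

For Theorem A we cut the leaves into disks with a triangulation. Since $b_1=0$, every leaf spirals onto one of finitely many closed curves. We give each disk an exit side, so that successive exits lead into these spirals. The holonomy across the remaining sides can be prescribed almost freely, and it determines the holonomy across the exits. A random choice gives hyperbolic holonomy, except in finitely many leaves that had to be held fixed. Doing the construction a second time removes the exceptions.

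\head{What was previously known}

Left-orderability was known when $b_1>0$, when the foliation is $\R$-covered \cite{BRW}, and for graph manifolds \cite{BC}. Thurston's universal circle \cite{CD} gives it when the Euler class of the foliation vanishes \cite{BH}. Zhao proved it for foliations with one-sided branching \cite{Zh1}, and for foliations whose sets of non-separated leaves can be ordered invariantly \cite{Zh2}; see \cite{Zh3} for further cases. The work closest to Theorem B is that of Zung \cite{Zu}. For a large family of surgeries on pseudo-Anosov mapping tori, he glued branches of the leaf space to get an equivariant monotone map to $\R$.

The idea of gluing branches is Zung's, and the role of unique continuation goes back to Haefliger \cite{Ha}. Pushing holonomy relations along leaves into annuli that absorb them is the idea behind Li's laminar branched surfaces \cite{Li1}; the ribbons used by Vogel \cite{Vo} are related. Foliations transverse to triangulations were studied by Calegari \cite{Ca1} and Dunfield \cite{Du}. Lemma \ref{haar} is a version of Sacksteder's results on invariant measures \cite{Sa}, and Lemma \ref{generic} is a Kupka--Smale statement for homeomorphisms.

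\head{The future}

The remaining implications of the L-space conjecture are not addressed here. Also, the equivariant map to $\R$ is constructed for foliations near $\F$. We do not know whether the leaf space of $\F$ itself always admits a non-constant, continuous, monotone, equivariant map to a line.

\section{Background}\label{background}

\head{Left orders}

A left order on a group is determined by its set of positive elements, and the space of left orders is compact. We use the following theorem of Boyer, Rolfsen and Wiest \cite[Theorem 1.1]{BRW}. \emph{The fundamental group of a compact, connected, orientable, irreducible $3$-manifold is left-orderable if and only if it has a non-trivial homomorphism to a left-orderable group.} The groups $\mathbb Z$ and $\mathrm{Homeo}_+(\R)$ are left-orderable.

\head{Taut foliations and leaf spaces}

Foliations are $C^0$, of codimension one, and co-oriented. The words \emph{above} and \emph{below} refer to the co-orientation. A foliation is \emph{taut} if each leaf meets a closed transversal. After an isotopy, a foliation of a $3$-manifold has smooth leaves and continuous tangent planes \cite{Ca2}.

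Let $\F$ be taut in a closed orientable $M\neq S^2\times S^1$. By the theorems of Novikov and Rosenberg, $M$ is irreducible and the leaf space $L$ of the lift of $\F$ to $\widetilde M$ is a simply connected $1$-manifold, possibly non-Hausdorff \cite[Chapter 4]{Ca4}. The intersection of two intervals of $L$ is connected. A compact leaf has non-zero intersection number with a closed transversal, so there are no compact leaves if $b_1(M)=0$.

If $E$ is a component of the complement of a compact subset of a leaf, and $E$ is not relatively compact in the leaf, then $E$ accumulates on every point of some minimal set.

\head{Triangulations}

By Thurston's jiggling lemma \cite{Th}, there are arbitrarily fine simplicial triangulations in general position with respect to $\F$. On each simplex, $\F$ is conjugate to the foliation by level sets of an affine function that separates the vertices. The edges are transversals, and we orient them upward. The \emph{long edge} of a simplex joins its lowest and highest vertices.

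In a triangle $\Delta$ with vertices $v_0<v_1<v_2$, sliding along leaves gives an increasing homeomorphism $\varphi_\Delta:e_{02}\to e_{01}\cup e_{12}$, the \emph{face map}. These maps satisfy:
\begin{itemize}
\item[$(*)$] in each tetrahedron, the two induced maps $e_{03}\to e_{01}\cup e_{12}\cup e_{23}$ agree.
\end{itemize}
Conversely, any increasing homeomorphisms $\varphi_\Delta$ satisfying $(*)$ define a co-oriented foliation. Indeed, $(*)$ says that the boundary of each tetrahedron is filled by closed curves, which we span by disks; the local picture at a vertex depends only on the orientations of the edges. Two such foliations are \emph{close} if their face maps are uniformly close.

Each leaf is a cell complex. Its $1$-cells, in triangles, are called \emph{arcs}. Its $2$-cells, in tetrahedra, are called \emph{disks}. Condition $(*)$ says that the holonomy around each disk is trivial. The arcs of a triangle, and the disks of a tetrahedron, are parametrized by the interior of the long edge. So the set $T$ of all disks is a finite union of open intervals. A \emph{dual path} is a sequence of disks in which consecutive terms share an arc. It carries a neighborhood in $T$ of its first disk onto neighborhoods of the others. The \emph{star} of a vertex is the union of the disks containing it, and is a closed $2$-cell in its leaf.

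\section{Pseudogroups of the line}\label{pseudo}

In this section $X$ is a countable disjoint union of open intervals. A pseudogroup $\PP$ on $X$ consists of homeomorphisms between open sets, which may reverse orientation. It is closed under composition, inversion, restriction and gluing. The group of germs of $\PP$ fixing $x$ is the \emph{isotropy group} $\PP_x$. If $\PP$ is countably generated, then its orbits are countable, and countably many elements defined on intervals represent all its germs.

\subsection{Adding a generator in general position}

Let $\PP$ be countably generated. Let $N$ be a countable union of orbits that contains all points with non-trivial isotropy. Given a homeomorphism $\psi:U\to U'$ between open intervals of $X$, form a graph $Y_\psi$. Its vertices are the orbits of $\PP$, and each $t\in U$ gives an edge from the orbit of $t$ to the orbit of $\psi(t)$. A \emph{feature} of $Y_\psi$ is a vertex contained in $N$, or an embedded cycle. Going around a cycle gives a \emph{return germ}.

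A \emph{fine neighborhood} of $\psi_0:U\to U'$ is a set of homeomorphisms $U\to U'$ defined by $|\psi(t)-\psi_0(t)|<\epsilon(t)$, where $\epsilon$ is continuous and positive.

\begin{lemma}\label{generic}
Every fine neighborhood of $\psi_0$ contains a homeomorphism $\psi$ such that:
\begin{enumerate}
\item $Y_\psi$ has only countably many embedded cycles, and each return germ is a contraction or the inverse of one;
\item no component of $Y_\psi$ contains two features.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $U$ with $(0,1)$. Choose smooth functions $\beta_n:U\to[0,1]$, with compact support $A_n$ and equal to $1$ on an open interval $I_n$. Choose them so that every neighborhood of every $t\in U$ contains some $A_n$ with $t\in I_n$. Put
$$\psi=\psi_0\circ f,\qquad f(t)=t+\sum_n\beta_n(t)(\xi_n+\eta_nt).$$
The $\xi_n,\eta_n$ are independent random variables, uniform in $[-\delta_n,\delta_n]$. If the $\delta_n$ decrease fast enough, then $f$ is always an increasing $C^1$ diffeomorphism of $U$ and $\psi$ lies in the given neighborhood. We show that (1) and (2) hold almost surely. The events considered are analytic sets, so Fubini's theorem applies.

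Fix $n$ and all the variables other than $\xi=\xi_n$ and $\eta=\eta_n$. This fixes $\psi$ outside $A_n$. On $I_n$ we have $f(t)=f_n(t)+\xi+\eta t$, with $f_n$ fixed.

\smallskip\noindent\textbf{Claim.} \emph{Let $v$ be a fixed homeomorphism from an open subinterval of $I_n$ into $U$. For almost every $(\xi,\eta)$, the germ of $v^{-1}f$ at each solution of $f(t)=v(t)$ is a contraction or the inverse of one.}

\smallskip
The graph of $v$ is rectifiable, since $v$ is monotone. Parametrize it by arclength as $(t(s),y(s))$. The solutions are given by $H(s)=\xi$, where
$$H(s)=y(s)-f_n(t(s))-\eta t(s)$$
is locally Lipschitz. Consider three sets of parameters $s$:
\begin{itemize}
\item[--] those where the curve is not differentiable with unit speed, a null set;
\item[--] among the others, those where $\dot y=(f_n'+\eta)\dot t$, so that $\dot H=0$;
\item[--] among the others, those where $\dot y=-(f_n'+\eta)\dot t$.
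\end{itemize}
The sets of the third kind are disjoint for distinct $\eta$, so they are null for all but countably many $\eta$. A Lipschitz function sends null sets, and the set where its derivative vanishes, to null sets. So for almost every $(\xi,\eta)$ no solution lies in any of the three sets. At each solution $t$, the ratio $|v(t')-v(t)|/|f(t')-f(t)|$ then has a limit in $[0,\infty]$ different from $1$ as $t'\to t$. Hence $v^{-1}f$ or its inverse shrinks distances to $t$ by a definite factor, and is a contraction. This proves the Claim.

\smallskip
Let $t$ be an edge of an embedded cycle. Choose $n$ such that $t\in I_n$ and $A_n$ contains no other edge of the cycle. The return germ has the form $w^{-1}\psi$, where $w$ belongs to the pseudogroup generated by $\PP$ and $\psi|_{U-A_n}$. That pseudogroup is countably generated and does not depend on $(\xi_n,\eta_n)$. Apply the Claim to the countably many maps $v=\psi_0^{-1}w$, for each $n$. Fixed points of contractions are isolated, so we obtain (1).

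Suppose that a component has two features. Attach a formal loop to each vertex contained in $N$. The component then contains a theta graph, a dumbbell or a figure eight. In each case there is a genuine edge $t$ both of whose ends are joined to a feature in $Y_\psi-\{t\}$. Choose $n$ such that $t\in I_n$ and $A_n$ contains none of the finitely many other edges involved.

Let $N_n\subset X$ be the set of points joined to a feature in the subgraph whose edges are those in $U-A_n$. It does not depend on $(\xi_n,\eta_n)$, and it is almost surely countable by (1). We have $t\in N_n$ and $\psi(t)\in N_n$. But for a fixed $t\in I_n$, the distribution of $\psi(t)$ given the other variables has no atoms. So this event has probability zero, which proves (2).
\end{proof}

The orbits of $\langle\PP,\psi\rangle$ are the components of $Y_\psi$, and closed paths in a tree backtrack. Therefore, for $\psi$ as in the lemma:
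\begin{itemize}
\item[--] distinct orbits in $N$ remain distinct, and the isotropy groups of points of $N$ do not change;
\item[--] in a component containing a cycle, the isotropy groups are generated by contractions;
\item[--] in a component with no feature, the isotropy groups are trivial.
\end{itemize}

\subsection{Tame pseudogroups}

A \emph{reflection} at $x$ is an orientation reversing germ of order two fixing $x$.

\begin{define}
A \emph{tame pseudogroup} is a countably generated pseudogroup $\PP$, together with a reflection $\iota_x\in\PP_x$ for each $x$ in some invariant countable set. We call $\iota_x$ the \emph{mirror} at $x$. We require that:
\begin{itemize}
\item[--] $g\iota_xg^{-1}=\iota_{g(x)}$ for every germ $g$ of $\PP$ at a point $x$ with a mirror;
\item[--] only countably many points have non-trivial isotropy;
\item[--] at a point without a mirror, the isotropy group is trivial or generated by a contraction.
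\end{itemize}
A tame pseudogroup $\PP'\supset\PP$ is a \emph{tame extension} of $\PP$ if it keeps the mirrors of $\PP$, and $\PP'_x=\PP_x$ whenever $\PP_x$ is non-trivial and $x$ has no mirror in $\PP'$.
\end{define}

The union of a countable chain of tame extensions is a tame extension of each term. Notice that $\iota_x$ is central in $\PP_x$. No other restriction is placed on the isotropy at a point with a mirror.

\begin{lemma}[unique continuation]\label{unique}
Two elements of a tame pseudogroup that are defined on the same interval, and have the same germ at one point, are equal.
\end{lemma}

\begin{proof}
The set where the germs agree is open. Suppose that one of its components has an endpoint $b$ in the interval. The two maps then differ by an element $g\in\PP_b$ that is the identity on one side of $b$. If $b$ has a mirror, then $g$ commutes with it, and is the identity on the other side too. Otherwise $g$ is trivial or a power of a contraction, hence trivial. In both cases the germs agree at $b$, a contradiction.
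\end{proof}

\begin{lemma}\label{mirror}
For every tame $\PP$ and every $x\in X$, there is a tame extension in which $x$ has a mirror.
\end{lemma}

\begin{proof}
Suppose that $x$ has no mirror. Take a coordinate in which $x=0$ and the generator $k$ of $\PP_x$, if there is one, is $t\mapsto\pm t/2$. We build a reflection $\iota$ commuting with $\PP_x$ from an arbitrary homeomorphism $\psi$ of the following kind.

\begin{itemize}
\item[--] If $\PP_x$ is trivial, take a decreasing $\psi:(0,\epsilon)\to(-\epsilon,0)$. Let $\iota$ be $\psi$ on one side and $\psi^{-1}$ on the other.
\item[--] If $k(t)=t/2$, choose small $s>0>s'$ and a decreasing $\psi:(s/2,s)\to(s',s'/2)$. Let $\iota$ be the involution commuting with $k$ that extends $\psi$. It sends $s$ to $s'$.
\item[--] If $k(t)=-t/2$, choose small $s>s'>s/4>0$ and an increasing $\psi:(s',s)\to(s/4,s')$. There is a unique increasing $m$ that extends $\psi$, commutes with $k$, and satisfies $m^2=k^2$. It sends $s$ to $s'$. Let $\iota=km^{-1}$.
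\end{itemize}

In the last two cases choose $s,s'$ with trivial isotropy and in distinct orbits. Let $N$ consist of the points with non-trivial isotropy and the orbits of $x,s,s'$. Choose $\psi$ by Lemma \ref{generic}, and add it to $\PP$. The isotropy on $N$ is unchanged, and all new isotropy groups are generated by contractions.

Next, in the last two cases, add $\iota$ or $m$ on a small neighborhood of $s$. The only new germ of this map is the one at $s$. It joins two distinct orbits with trivial isotropy, so it creates no isotropy.

Now all germs of $\iota$ near $x$, except the one at $x$, belong to the pseudogroup. Adding $\iota$ changes the isotropy only on the orbit of $x$. At $x$ the new group is generated by $\PP_x$ and $\iota$, so $\iota$ is central. Declare $\iota$ to be the mirror at $x$, and transport all mirrors along the enlarged orbits. This is well defined because each mirror is central in its isotropy group.
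\end{proof}

\subsection{Completion}

Let $f\in\PP$ be defined on an open interval with an endpoint $b\in X$, and suppose that $f$ has a limit $b'\in X$ at $b$. If $f$ does not extend in $\PP$ to a neighborhood of $b$, we call its one-sided germ at $b$ a \emph{loose end}. A pseudogroup is \emph{complete} if it has no loose ends.

\begin{proposition}\label{complete}
Every tame pseudogroup is contained in a complete pseudogroup that has the unique continuation property.
\end{proposition}

\begin{proof}
We first remove one loose end $f$. By Lemma \ref{mirror} we may assume that $b$ and $b'$ have mirrors. Define $\hat f$ near $b$ by $\hat f(b)=b'$ and
$$\hat f=f\ \text{ on the side where $f$ is defined},\qquad
\hat f=\iota_{b'}\circ f\circ\iota_b\ \text{ on the other side}.$$
This is a homeomorphism near $b$. Its germs at points other than $b$ belong to $\PP$, and its germ at $b$ conjugates $\iota_b$ to $\iota_{b'}$. So adding $\hat f$ affects only the orbits of $b$ and $b'$, and all generators still respect the mirrors. Hence $\langle\PP,\hat f\rangle$ is a tame extension.

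By Lemma \ref{unique}, each element of a tame $\PP$ defined on an interval has a unique maximal continuation. There are countably many such continuations, so there are countably many loose ends. Treating them in turn, we obtain a tame extension $\PP^+$ in which all loose ends of $\PP$ have been continued.

For countable ordinals $\alpha$ define $\PP_0=\PP$ and $\PP_{\alpha+1}=\PP_\alpha^+$, taking unions at limit ordinals. All these pseudogroups are tame. Let $\Q$ be the pseudogroup they generate. The domain of an element of $\Q$ is Lindel\"of, so the element belongs to a single $\PP_\alpha$. It follows that $\Q$ has unique continuation. It is complete, because a loose end of $\PP_\alpha$ is continued in $\PP_{\alpha+1}$.
\end{proof}

\subsection{Proof of Theorem B}

Take a countable foliated atlas, with transverse coordinates $f_i:U_i\to X_i$, where the $X_i$ are open intervals. The holonomy pseudogroup on $X=\bigsqcup X_i$ is tame, with no mirrors. Apply Proposition \ref{complete}, and let $\Q$ now denote the orientation preserving part of the result. It is still complete and has unique continuation.

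A \emph{$\Q$-line} is a linearly ordered set that is a connected $1$-manifold without boundary in the order topology, together with an atlas of increasing charts into $X$ whose transition maps lie in $\Q$. We allow long lines. A \emph{$\Q$-map} is a map that is given by $\Q$ in charts. Such lines have the cardinality of the continuum, and an increasing union of $\Q$-lines is a $\Q$-line. By Zorn's lemma, $X_1$ is an open interval in a maximal $\Q$-line $R$.

We claim that any $\Q$-map $f$ from an open interval of a $\Q$-line $R'$ into $R$ extends uniquely to all of $R'$. Take its maximal continuation, and suppose that the domain has, say, an upper endpoint $b\in R'$. If $f$ is bounded above, then it has a limit at $b$, and completeness extends it. If not, we can use $f$ to glue $\{t\geq b\}\subset R'$ to the top of $R$, which contradicts maximality. This proves the claim.

Taking $R'=R$, and applying the claim to $f$ and to $f^{-1}$, we see that every local $\Q$-map of $R$ extends to a unique automorphism of $R$. Since $M$ is connected, the claim also gives, by induction along overlapping charts, a $\Q$-embedding $e_i:X_i\to R$ for each $i$. On overlaps, the maps $e_if_i$ differ locally by uniquely determined automorphisms of $R$. Thus $\F$ has a transverse $(\mathrm{Aut}\,R,R)$-structure.

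Continuation along paths in the simply connected space $\widetilde M$ gives a developing map $\mathrm{dev}:\widetilde M\to R$, equivariant for a homomorphism $\pi_1(M)\to\mathrm{Aut}\,R$. It is constant on leaves and strictly increasing on positive transversals. Its image is open, connected, $\sigma$-compact and invariant, so it is a copy of $\R$ on which $\pi_1(M)$ acts. \qed

\section{Sinks of a taut foliation}\label{sinks}

In this section and the next, $M$ is closed and orientable, $b_1(M)=0$, and $\F$ is taut. Put $G=\pi_1(M)$. The leaves are orientable and non-compact. In particular, each minimal set meets open transversals in sets without isolated points.

\subsection{Holonomy in a minimal set}

\begin{lemma}\label{haar}
Each minimal set $\mu$ contains a leafwise loop whose holonomy moves points of $\mu$ lying below the loop and arbitrarily close to it.
\end{lemma}

\begin{proof}
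Suppose not. Let $\tilde\mu\subset L$ be the corresponding closed invariant set. Fix $x\in\tilde\mu$ and a decreasing basis of open intervals $K_n$ around $x$. Call a compact interval of $L$ \emph{large} if its interior meets $\tilde\mu$.

We claim that if $V$ is large, then for $n$ big enough no translate of $K_n$ contains $V$. By minimality there is $\gamma\in G$ such that $\gamma x$ is in the interior of $V$ and above some point $y\in V\cap\tilde\mu$. For $n$ big, $\gamma K_n$ lies in $V$ and above $y$. If $V\subset gK_n$, then $h=\gamma g^{-1}$ maps $V$ into $\gamma K_n$. The points $h^jy$ then increase strictly to a fixed point of $h$ in $V\cap\tilde\mu$. This gives a loop as in the statement, contrary to our assumption.

For a compact interval $I$, let $N_n(I)$ be the least number of translates of $K_n$ that cover $I\cap\tilde\mu$. It is finite by minimality. By tautness there is a large interval of the form $I_0=[y_0,g_0y_0]$. We record three facts.

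First, $N_n(I_0)\to\infty$. Indeed, $I_0$ contains any desired number of disjoint large intervals. A translate of $K_n$ meets $I_0$ in a connected set, so for $n$ big it meets at most two of them.

Second, $N_n(I)\leq C_IN_n(I_0)$, where $C_I$ is the number of translates of $I_0$ needed to cover $I\cap\tilde\mu$.

Third, if a point cuts $I$ into $I'$ and $I''$, then
$$N_n(I)\leq N_n(I')+N_n(I'')\leq N_n(I)+2,$$
because at most two members of a minimal cover contain that point.

So an ultralimit $\ell(I)=\lim N_n(I)/N_n(I_0)$ is finite, additive and $G$-invariant, and $\ell(I_0)=1$. As $L$ is simply connected, there is a function $u:L\to\R$, unique up to a constant, with $u(b)-u(a)=\ell([a,b])$ for every positively oriented interval $[a,b]$. Then $g\mapsto u\circ g-u$ is a homomorphism $G\to\R$ taking the value $1$ at $g_0$. This contradicts $b_1(M)=0$.
\end{proof}

\begin{define}
A \emph{sink} is an oriented embedded closed curve $c$ in a leaf $\nu$ such that:
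\begin{enumerate}
\item the holonomy of $c$ moves every point that is below $c$, and close to it, strictly towards $c$;
\item no component of $\nu-c$ is relatively compact in $\nu$.
\end{enumerate}
\end{define}

\begin{lemma}\label{sink}
Each minimal set $\mu$ contains a sink on which $\mu$ accumulates from below. There are only finitely many minimal sets.
\end{lemma}

\begin{proof}
In a leaf of $\mu$, the loops whose holonomy fixes all nearby points of $\mu$ on the lower side form a normal subgroup of the fundamental group. The fundamental group is generated by embedded loops. So the loop $a$ of Lemma \ref{haar} can be taken to be embedded.

Let $h$ be its holonomy. Choose $x\in\mu$ just below $a$ with $h(x)\ne x$, and let $z$ be the first fixed point of $h$ above $x$. Reversing $a$ if necessary, $h^n(x)$ increases to $z$. The lift $c$ of $a$ through $z$ is embedded, lies in $\mu$, and satisfies (1). Moreover, $\mu$ accumulates on it from below.

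If (2) fails, then $c$ bounds a compact subsurface $S$ of its leaf. This is not a disk, so $\pi_1(S)$ is generated by non-separating embedded loops in the interior of $S$. One of these, $a'$, moves points of $\mu$ accumulating from below, since $c$ does. Apply the previous paragraph to $a'$, with $x$ very close to $S$, to get a curve $c'$.

If $c'=a'$, then $c'$ is non-separating and (2) holds. Otherwise $c'$ lies strictly below $S$. Choose paths in $S-a'$ from the two sides of $a'$ to $c$. They lift to the leaf of $c'$, and can be continued by spiraling onto $c$. This gives proper rays that start on the two sides of $c'$ and do not meet it again. So (2) holds for $c'$.

Choose such a sink in each minimal set. The leaves that spiral onto it from below form an open set, which contains that minimal set and meets no other. These open sets cover $M$, so there are finitely many.
\end{proof}

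\subsection{Blocks}

Choose sinks $c_1,\dots,c_r$ by Lemma \ref{sink}, one in each minimal set. Choose a triangulation in general position, so fine that the disks meeting $c_i$ lie in an annular neighborhood of $c_i$ in its leaf. Move it slightly so that the vertices lie in distinct leaves, none of which contains one of the $c_i$.

The disks meeting $c_i$ contain a simple closed dual path homotopic to $c_i$. From now on $c_i$ denotes this dual path. Let $\Sigma_i$ be the union of its disks and of the relatively compact components of their complement in the leaf. By property (2) of a sink, these components are open $2$-cells inside the annular neighborhood. So $\Sigma_i$ is a finite complex with $\pi_1(\Sigma_i)=\mathbb Z$, generated by $c_i$.

The complexes $\Sigma_i$ and the stars of the vertices are the \emph{blocks}. No component of the complement of a block in its leaf is relatively compact.

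\begin{define}
A foliation given by face maps for this oriented triangulation is \emph{admissible} if:
\begin{itemize}
\item[(A1)] the blocks are subcomplexes of distinct leaves;
\item[(A2)] the holonomy of each $c_i$ moves nearby points below $c_i$ strictly towards it;
\item[(A3)] for each disk outside the blocks there is an $i$ such that the disk can be joined, by dual paths avoiding the blocks, to disks below $c_i$ and arbitrarily close to it.
\end{itemize}
\end{define}

The foliation $\F$ is admissible. To check (A3), remove the block, if any, from the leaf of the given disk. The component containing the disk accumulates on a minimal set, and that minimal set accumulates on its sink from below.

\section{Rebuilding the foliation}\label{rebuild}

\begin{proposition}\label{build}
Let $\G$ be an admissible foliation, and let $\mathcal C$ be a countable set of its leaves. Arbitrarily close to $\G$ there is an admissible foliation $\G'$ with the following properties. There is a finite union $P$ of disks common to $\G$ and $\G'$ such that:
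\begin{enumerate}
\item each block is a component of $P$, and the other components lie in leaves of $\G$ that are not in $\mathcal C$;
\item each component of $P$ that lies in a plane leaf of $\G$ is simply connected;
\item each leaf of $\G'$ that meets $P$ deformation retracts to one component of $P$;
\item the other leaves of $\G'$ are planes, except for countably many annuli, whose holonomy groups are generated by contractions;
\item the holonomy of each $c_i$ in $\G'$ is a contraction.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a disk of $\G$ \emph{ordinary} if its leaf contains no block and is not in $\mathcal C$. All but countably many disks are ordinary.

\medskip\noindent\textbf{Step 1: exits.}
Let $O\subset T$ be a union of small disjoint open intervals: one around each disk of each block, and one at each end of each component of $T$. The disks of the blocks cut $O$ into \emph{half-intervals}; the intervals at the ends also count as half-intervals. To each half-interval we assign a face of its tetrahedron, its \emph{local exit}.
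\begin{itemize}
\item[--] Next to a disk of a star, exit through the arc opposite the vertex.
\item[--] At an end of $T$, the disks cut off a corner at a vertex. Follow a shortest dual path around that vertex to the disks next to its star.
\item[--] Above a disk of $\Sigma_i$, follow a shortest dual path leaving $\Sigma_i$.
\item[--] Below a disk of $c_i$, follow $c_i$. Below any other disk of $\Sigma_i$, follow a shortest dual path in $\Sigma_i$ to $c_i$.
\end{itemize}
Let $W$ be the union of the half-intervals below the disks of the $c_i$. By (A2), we can arrange that the local exits map $W$ into itself, and that the lower endpoints of $W$ are ordinary. Every disk of $W$ then spirals onto a sink.

Take $O$ small enough for two further properties to hold. It contains no disk that is outside the blocks and shares an arc with a block. Also, following local exits from any half-interval leads into $W$ or out of $O$ in a bounded number of steps.

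The set $T-O$ is compact. By (A3), each of its disks is joined to $W$ by a dual path avoiding the blocks. Choose an open interval around the disk, with ordinary endpoints, whose closure is carried along this path into $W$ without meeting a block. Finitely many such intervals cover $T-O$. We call them, and their successive images along their paths, \emph{ribbon intervals}. Each has a \emph{length}, the number of steps that remain in its path.

We now assign an \emph{exit} to each disk $D$ outside the blocks. If $D\in W$, use the local exit. If $D\notin W$ lies in a ribbon interval, use the next step of a ribbon interval of least length containing $D$, breaking ties by a fixed order. Otherwise $D\in O$, and we use the local exit.

Successive exits define the \emph{exit path} of $D$. It never enters a block. It reaches $W$ in a bounded number of steps and then spirals onto a sink, passing through infinitely many distinct disks. Each disk outside the blocks lies on the exit paths of only finitely many disks, because a backward path can stay in $W$ for only finitely many steps.

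\medskip\noindent\textbf{Step 2: pinned disks.}
Let $E$ be a finite set consisting of the disks of the blocks, the lower endpoints of $W$, the endpoints of the ribbon intervals, and any further ordinary disks we wish. The exit face is locally constant on $T-E$.

Call a disk \emph{pinned} if it is in $E$ or its exit path meets $E$. Let $P$ be the union of the pinned disks, which are finite in number. Its arcs and $0$-cells are also called pinned. Property (1) holds because exit paths do not enter blocks.

The exit path of an unpinned disk contains no pinned disk, and leaves every compact subset of its leaf. So no component of the complement of $P$ in a leaf is relatively compact. This gives (2).

We will only consider face maps that agree with those of $\G$ on the pinned arcs. By putting enough ordinary disks in $E$, we make the pinned arcs as dense as we like, in the domain and in the image of each face map. All these face maps are then as close as we like to those of $\G$.

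The pinned disks cut $T$ into finitely many open intervals, the \emph{sectors}. The pinned arcs cut the set of arcs of each triangle into finitely many open intervals, the \emph{bands}. To give the face maps is to give, for each band, an increasing homeomorphism between two fixed open subintervals of edges.

An unpinned disk has an unpinned exit arc. So the exit arcs of a sector form a single band, its \emph{exit band}, and this band leads into a single sector. Hence the sectors are the vertices of a finite directed graph, with one edge leaving each vertex. By Step 1 this graph has one cycle for each $c_i$, formed by the sectors immediately below the disks of $c_i$, and no other cycles. Each cycle has length at least three, since the triangulation is simplicial. So distinct sectors have distinct exit bands. The remaining bands are called \emph{free}.

\medskip\noindent\textbf{Step 3: solving the relations.}
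Suppose that the maps on the free bands have been chosen. Over a sector $J$, condition $(*)$ is equivalent to a formula for the map on the exit band of $J$, in terms of the maps on the other bands adjacent to $J$. Those bands are free, or are exit bands of sectors leading into $J$. By induction on the directed graph, the maps on the exit bands of all sectors outside the cycles are determined.

Now let $J_0,\dots,J_{m-1}$ be the cycle below $c_i$. Apart from the exit bands of the cycle, all bands adjacent to these sectors already have their maps. The arcs running along the left side of the cycle give a holonomy map $h_L$, and those along the right side give $h_R$. Each maps a half-open interval $[a,z)$ of an edge into itself, where $z$ is a $0$-cell of $\Sigma_i$.

Let $\theta$ be the holonomy from left to right across the face through which $J_0$ is entered. Tracing disks backward around the cycle, the relations over $J_0,\dots,J_{m-1}$ amount to the following. They prescribe $\theta$ on the initial fundamental domain $[a,h_L(a)]$, with $\theta(h_L(a))=h_R(\theta(a))$. They require
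$$\theta\circ h_L=h_R\circ\theta .$$
Finally, they express the other exit maps of the cycle in terms of $\theta$.

Suppose that the following condition holds:
\begin{itemize}
\item[(L)] for each $i$, the maps $h_L$ and $h_R$ move every point of their half-open intervals strictly upward.
\end{itemize}
Then the iterates of the fundamental domains exhaust both intervals, and the equation has a unique solution $\theta$, which is a homeomorphism. Thus any maps on the free bands that satisfy (L) determine face maps satisfying $(*)$, and hence a foliation $\G'$.

\medskip\noindent\textbf{Step 4: the choice on the free bands.}
The maps of $\G$ satisfy (L). We first adjust the holonomy above each $\Sigma_i$.

The local exits above $\Sigma_i$ have no cycle, and all lead out of $\Sigma_i$. Collapse each disk of $\Sigma_i$ through its upper exit arc, starting with those whose exit leaves $\Sigma_i$. What remains is a graph with fundamental group $\mathbb Z$, so it has exactly one embedded cycle. The band just above each arc of this graph is free, because no outside disk exits into $\Sigma_i$. By $(*)$, the upper holonomy germ of $c_i$ is conjugate to the composition of the maps on these bands around the cycle. Each band occurs once in this composition.

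Change the map on one of these bands, near its lower end, so that the following holds:
\begin{itemize}
\item[(U)] for each $i$, this composition moves every point of some interval $(z,z']$ just above $\Sigma_i$ strictly downward.
\end{itemize}
We can make the change with arbitrarily small support. It then changes $h_L$ and $h_R$ by a small amount, and not at all near their upper ends. So (L) still holds.

Conditions (L) and (U) persist in sufficiently small fine neighborhoods of these maps. Indeed, they are strict inequalities for finitely many compositions. As the variable tends to $\Sigma_i$, the arguments of the maps being composed tend to ends of bands. So each compact part of a band affects only a compact part of each inequality.

Within these fine neighborhoods, choose the maps on the free bands one at a time by Lemma \ref{generic}. Here $X$ is the union of the open edges. We start with the trivial pseudogroup, and with $N$ the set of pinned $0$-cells in $X$. After each choice, we enlarge $N$ to the union of the components that contain a feature.

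Let $Y$ be the graph formed by all $0$-cells in $X$ and all arcs in free bands, for the resulting foliation $\G'$. By induction, each component of $Y$ is of one of three kinds:
\begin{itemize}
\item[--] a tree with no pinned $0$-cell;
\item[--] a tree with exactly one pinned $0$-cell;
\item[--] a graph with no pinned $0$-cell and exactly one cycle, whose holonomy, suitably oriented, is a contraction.
\end{itemize}
Only countably many components are of the third kind.

\medskip\noindent\textbf{Step 5: the leaves of $\G'$.}
The sectors, the bands and their adjacencies are the same for $\G'$ as for $\G$. By (L), the exit path of an unpinned disk of $\G'$ spirals onto a sink, and each unpinned disk lies on only finitely many exit paths. Define the \emph{height} of an unpinned disk as the length of the longest exit path of unpinned disks ending at it.

The arcs of an unpinned disk, other than its exit arc, are pinned, or free, or exit arcs of disks of smaller height. So we can build the leaves from $Y\cup P$ by attaching each unpinned disk together with its exit arc, in order of height. Each attachment is an elementary expansion. Therefore each leaf of $\G'$ deformation retracts to a component of $Y\cup P$.

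The description of $Y$ now gives (3) and (4), since the leaves are orientable surfaces. Conditions (L) and (U) give (5), and hence (A2). Property (3) gives (A1). For unpinned disks, (A3) follows from their exit paths. A pinned disk outside the blocks can follow its exit path in $\G$ for as long as that path stays in $P$. Crossing the next exit arc in $\G'$, it reaches an unpinned disk. So (A3) holds for it too.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{build} to $\F$, with $\mathcal C$ empty. We get an admissible foliation $\F_1$ close to $\F$, in which all but countably many leaves are planes. Apply the proposition again to $\F_1$, taking for $\mathcal C$ the set of leaves that are not planes. This gives $\F_2$, close to $\F_1$.

By (1) and (2), each component of the new complex $P$ is simply connected or is one of the $\Sigma_i$. By (3), (4) and (5), all leaves of $\F_2$ are planes except for countably many annuli, whose holonomy groups are generated by contractions.
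\end{proof}

\section{Proof of the Main theorem}

If $M=S^2\times S^1$ there is nothing to prove. Otherwise $M$ is irreducible. If $b_1(M)>0$, then $G=\pi_1(M)$ is left-orderable by the theorem of Boyer, Rolfsen and Wiest. So assume that $b_1(M)=0$.

By Theorem A there are foliations $\F_n$ with hyperbolic holonomy converging to $\F$. Theorem B gives homomorphisms $\rho_n:G\to\mathrm{Homeo}_+(\R)$ and equivariant maps $\mathrm{dev}_n:\widetilde M\to\R$. If $\rho_n$ were trivial, then $\mathrm{dev}_n$ would descend to a continuous function on $M$ that increases strictly along transversals. Such a function has no maximum, which is impossible. So $\rho_n$ is non-trivial, and $G$ is left-orderable by the same theorem.

It remains to prove the second statement. Fix a left order $<_0$ on $G$. Let $\lambda\in L$ be the leaf through the lift of the base point, and let $t\in\lambda$ be an interior point of a lifted edge. Put $y_n=\mathrm{dev}_n(t)$. Define a left order $<_n$ by declaring $g$ positive if $\rho_n(g)y_n>y_n$, or if $\rho_n(g)y_n=y_n$ and $g>_01$.

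Let $g$ be represented by a positively transverse loop at the base point. There is then a positively oriented interval in $L$ from $\lambda$ to $g\lambda$. The images of the open edges cover $L$. So $t$ is joined to $gt$ by a finite chain that alternates between non-degenerate upward segments of edges and leafwise paths of arcs avoiding the vertices. We may assume that the chain begins and ends with a segment.

Such a chain survives a small change of the face maps. Keep the top of each segment, and follow the same faces from there; the bottom of the next segment moves only slightly. Hence $\mathrm{dev}_n(gt)>\mathrm{dev}_n(t)$ for $n$ large, that is, $g>_n1$. Every such $g$ is therefore positive in any accumulation point of the orders $<_n$. \qed

\section{Applications}\label{applications}

\head{Pseudo-Anosov flows}

\begin{corollary}
Let $M$ be a closed orientable $3$-manifold with a pseudo-Anosov flow whose stable foliation is co-orientable off the singular orbits. Then $\pi_1(M)$ is left-orderable.

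In particular, if $H^1(M;\mathbb Z/2)=0$ and $\pi_1(M)$ is not left-orderable, then every pseudo-Anosov flow in $M$ has a singular orbit with an odd number of prongs.
\end{corollary}

\begin{proof}
Split the singular stable leaves open. The complementary regions of the resulting lamination are bundles of ideal polygons with alternately co-oriented sides. Filling them with monkey saddles \cite[Example 4.22]{Ca4} gives a co-oriented foliation without compact leaves. It is taut, and the Main theorem applies.

If all the numbers of prongs are even, then the obstruction to co-orientability vanishes on the meridians of the singular orbits. So it comes from a class in $H^1(M;\mathbb Z/2)$. This gives the second statement.
\end{proof}

No assumption is made on transitivity, on the torus decomposition, or on the rotation of the prongs along the singular orbits. Compare \cite{Zu,Zh2}.

\head{Anosov flows in higher dimensions}

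Consider an Anosov flow in a closed manifold of any dimension, whose weak stable foliation has codimension one and is co-oriented. The leaves with non-trivial holonomy are those containing a periodic orbit. There are countably many of them, and each has holonomy group generated by a contraction. So Theorem B applies directly: the stable leaf space maps equivariantly onto $\R$ by a local homeomorphism, even when it branches.

\head{Dehn surgery and Heegaard genus two}

Li and Roberts \cite{LR} proved that for every non-trivial knot in $S^3$, all rational surgeries with slope in some open interval around $0$ carry co-oriented taut foliations. Li \cite{Li2} proved that a closed, orientable, irreducible $3$-manifold of Heegaard genus two with left-orderable fundamental group has a co-oriented taut foliation. Combining these results with the Main theorem gives the following.

\begin{corollary}
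For every non-trivial knot in $S^3$ there is an open interval around $0$ in which all rational surgeries have left-orderable fundamental group.
\end{corollary}

\begin{corollary}
A closed, orientable, irreducible $3$-manifold of Heegaard genus two has a co-oriented taut foliation if and only if its fundamental group is left-orderable.
\end{corollary}

{\footnotesize
\begin{thebibliography}{BGW}
\bibitem[BF]{BF} T. Barbot, S. R. Fenley, \emph{Free Seifert pieces of pseudo-Anosov flows}, arXiv:1512.06341.
\bibitem[Bo]{Bo} J. Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016).
\bibitem[BC]{BC} S. Boyer, A. Clay, \emph{Foliations, orders, representations, L-spaces and graph manifolds}, Adv. Math. 310 (2017).
\bibitem[BGW]{BGW} S. Boyer, C. McA. Gordon, L. Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).
\bibitem[BH]{BH} S. Boyer, Y. Hu, \emph{Taut foliations in branched cyclic covers and left-orderable groups}, Trans. Amer. Math. Soc. 372 (2019).
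\bibitem[BRW]{BRW} S. Boyer, D. Rolfsen, B. Wiest, \emph{Orderable $3$-manifold groups}, Ann. Inst. Fourier 55 (2005).
\bibitem[Ca1]{Ca1} D. Calegari, \emph{Foliations transverse to triangulations of $3$-manifolds}, Comm. Anal. Geom. 8 (2000).
\bibitem[Ca2]{Ca2} D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001).
\bibitem[Ca3]{Ca3} D. Calegari, \emph{Problems in foliations and laminations of $3$-manifolds}, Proc. Sympos. Pure Math. 71 (2003).
\bibitem[Ca4]{Ca4} D. Calegari, \emph{Foliations and the geometry of $3$-manifolds}, Oxford University Press, 2007.
\bibitem[CD]{CD} D. Calegari, N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).
\bibitem[Du]{Du} N. Dunfield, \emph{Floer homology, group orderability, and taut foliations of hyperbolic $3$-manifolds}, Geom. Topol. 24 (2020).
\bibitem[Ha]{Ha} A. Haefliger, \emph{Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"ides}, Comment. Math. Helv. 32 (1958).
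\bibitem[Ju]{Ju} A. Juh\'asz, \emph{A survey of Heegaard Floer homology}, in New ideas in low dimensional topology, World Scientific, 2015.
\bibitem[KR]{KR} W. Kazez, R. Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).
\bibitem[Li1]{Li1} T. Li, \emph{Laminar branched surfaces in $3$-manifolds}, Geom. Topol. 6 (2002).
\bibitem[Li2]{Li2} T. Li, \emph{Taut foliations of $3$-manifolds with Heegaard genus two}, Duke Math. J. 173 (2024).
\bibitem[LR]{LR} T. Li, R. Roberts, \emph{Taut foliations in knot complements}, Pacific J. Math. 269 (2014).
\bibitem[OS]{OS} P. Ozsv\'ath, Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).
\bibitem[Sa]{Sa} R. Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. 87 (1965).
\bibitem[Th]{Th} W. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. 49 (1974).
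\bibitem[Vo]{Vo} T. Vogel, \emph{On the uniqueness of the contact structure approximating a foliation}, Geom. Topol. 20 (2016).
\bibitem[Zh1]{Zh1} B. Zhao, \emph{Left orderability and taut foliations with one-sided branching}, arXiv:2209.04752.
\bibitem[Zh2]{Zh2} B. Zhao, \emph{Left orderability and taut foliations with orderable cataclysm}, arXiv:2210.04719.
\bibitem[Zh3]{Zh3} B. Zhao, \emph{Left-orderability in Dehn fillings of pseudo-Anosov mapping tori}, arXiv:2604.04629.
\bibitem[Zu]{Zu} J. Zung, \emph{Taut foliations, left-orders, and pseudo-Anosov mapping tori}, arXiv:2006.07706.
\end{thebibliography}}

\end{document}
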